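\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\kb}{\overline{k}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sha}{\mathrm{I\!I\!I}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\labelenumi}{\alph{enumi})}

\title{Finite Groups with Composition Factors of Lie Type\\ as Galois Groups over $\F_p(t)$}
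\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $p$ be any prime. We show that a finite group is the Galois group of a regular extension of $\F_p(t)$ if each of its composition factors is cyclic, alternating of degree $\neq 6$, or of Lie type in characteristic $p$. The main step, carried out with additive polynomials, is that every finite embedding problem over $\F_q(t)$ has a weak solution after a substitution $t=f(s)$. This step also reduces the regular inverse Galois problem over any finite field to groups with trivial solvable radical, and it answers Yanchevski\u{\i}'s question on the unirationality of conic bundles over finite fields.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the inverse Galois problem over $\F_q(t)$, where $\F_q$ is a given finite field of characteristic $p$. A finite group is called regular over $\F_q$ if it is the Galois group of an extension of $\F_q(t)$ without new constants. All finite groups are expected to have this property. Fried and V\"olklein~\cite{FV} proved it for prime fields which are large in terms of the group. Over a fixed field, the known results mainly concern two separate kinds of groups. On one side, Shafarevich's theorem realizes the solvable groups over every global field \cite[9.6.1]{NSW}. On the other side there are many realizations of groups of Lie type in characteristic $p$. Abhyankar~\cite{Abh} and Elkies~\cite{Elkies} gave polynomials for classical groups, Nori~\cite{Nori} treated simply connected semisimple groups by means of the Lang map, and Albert and Maier~\cite{AM} obtained additive polynomials for the classical and several exceptional series from Matzat's Frobenius modules~\cite{Matzat}. For alternating groups and their products see \cite{Brink,BEF}.

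To pass from simple groups to the groups composed of them, one has to solve embedding problems. Matzat's GAR-realizations deal with non-abelian simple kernels, and split problems with abelian kernel are always solvable over Hilbertian fields \cite[Ch.\,IV]{MM}. The difficulty lies in Frattini kernels, as for a non-split extension of $\operatorname{PSL}_n(q)$ by an irreducible module in characteristic $\ell\neq p$. Here the obstruction need not vanish, and the available criteria impose conditions on the ramification of the extension to be embedded (see \cite[\S2.3]{Koenig}).

We remove this difficulty over all finite fields. Every finite embedding problem over $\F_q(t)$ turns out to have a weak solution after a substitution $t=f(s)$ which preserves the given Galois group (Theorem~\ref{thm:weak}). Combining this with twisted forms of the Lang map, we prove our main result (Theorem~\ref{thm:main}): \emph{if each composition factor of a normal subgroup $N$ of a finite group $G$ is cyclic, alternating of degree $\neq6$, or of Lie type in characteristic $p$, then $G$ is regular over $\F_q$ if and only if $G/N$ is.} There is no restriction on $q$ or on the way in which the factors are put together. Taking $N=G$, we find that all groups with these composition factors are regular over $\F_p$, and hence are Galois groups over every Hilbertian field of characteristic $p$. For function fields this extends Shafarevich's theorem to a class which is closed under extensions and contains the simple groups of Lie type in characteristic $p$. It also follows that all finite subgroups of $\GL_n(\overline{\F}_p)$ are regular over $\F_p$ once $p$ is large in terms of $n$.

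The idea of removing an embedding obstruction by a rational substitution is due to Mestre, who used it in characteristic zero for kernels of order $2$ and at most five branch points (see \cite{Mestre} and \cite[\S2.3]{Koenig}). Over finite fields, already the case of a quaternion algebra amounts to a question of Yanchevski\u{\i}: is every conic bundle over $\PP^1$ unirational? In odd characteristic, Mestre proved this when $q$ is large in terms of the number of singular fibres. Boughattas~\cite{Bou} proved it when the non-split fibres lie over rational points, apart from one point of degree at most $2$ and one point of odd degree; his introduction gives the history of the question. We obtain a positive answer in general (Corollary~\ref{cor:conic}). Our substitutions are built from the sub-linearized polynomials studied by Cohen~\cite{Cohen}. On a suitable finite field these act as permutations of a familiar shape (cf.~\cite{Zieve}), and the point is to prescribe this permutation while forcing all other preimages to have degree divisible by a given prime power.

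The inverse Galois problem over $\F_q(t)$ remains open for groups with other composition factors, in particular for factors of Lie type in characteristic different from $p$. Our method gives no control over the number of branch points, and it does not address the question in~\cite{AM} about generic polynomials.

\medskip
Section~\ref{sec:notation} contains the notation. Section~\ref{sec:method} provides the tools from Galois cohomology, introduces the torsors needed for proper solutions, and ends with a plan of the proof. The substitutions are constructed in Section~\ref{sec:poly} and applied to embedding problems in Section~\ref{sec:weak}. Section~\ref{sec:torsors} treats the possible chief factors family by family. The main theorem and its consequences follow in Section~\ref{sec:main}.

\section{Notation}\label{sec:notation}

\begin{table}[ht]
\centering
\begin{tabular}{lp{8cm}}
$k$, $\kb$ & the finite field $\F_q$ of characteristic $p$, and an algebraic closure\\
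$d(x)$ & the degree $[k(x):k]$ of $x\in\kb$\\
$\mu_m$ & the group of $m$-th roots of unity in $\kb$\\
$\phi_Q$ & the map $x\mapsto x^Q$\\
$\Gamma_K$ & the absolute Galois group of a field $K$\\
$\Sha^i(K,M)$ & the classes in $H^i(K,M)$ which vanish at all places of the global field $K$\\
$N_\theta$ & the finite \'etale $K$-group given by a finite group $N$ on which $\Gamma_K$ acts through $\theta$\\
$\Res_{L/K}$ & Weil restriction\\
$\G^F$ & the fixed points of an endomorphism $F$ of $\G$
\end{tabular}
\caption{Symbols used throughout}\label{tab}
\end{table}

\noindent
The basic symbols are listed in Table~\ref{tab}. Homomorphisms of Galois groups are always continuous. Let $K=k(t)$. A homomorphism $\rho$ from $\Gamma_K$ to a finite group is \emph{regular} if it is surjective on $\Gamma_{K\kb}$. Thus $G$ is regular over $k$ precisely if there is a regular homomorphism $\Gamma_K\to G$. A \emph{change of variable} is a finite separable extension $K'/K$ with $K'=k(s)$. If $L$ is the fixed field of the kernel of a regular $\rho$ and $K'$ is linearly disjoint from $L\kb$ over $K$, then the restriction of $\rho$ to $\Gamma_{K'}$ is again regular.

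A \emph{simple group of Lie type in characteristic $p$} is a non-abelian simple group of the form $\G^F/Z(\G^F)$, where $\G$ is a simple simply connected algebraic group over $\overline{\F}_p$ and $F$ is a Steinberg endomorphism. The Suzuki and Ree groups are included; the Tits group is not.

\section{The Method}\label{sec:method}

\subsection{Embedding Problems}

An embedding problem over a field $K$ consists of a surjection $\pi\colon G\to H$ of finite groups and a homomorphism $\rho\colon\Gamma_K\to H$. A \emph{lift}, or weak solution, is a homomorphism $\psi\colon\Gamma_K\to G$ with $\pi\psi=\rho$. If $M=\ker\pi$ is abelian, a lift exists if and only if the pullback of the extension class to $H^2(K,M)$ vanishes \cite[3.5.9]{NSW}. We use three standard facts about a finite Galois module $M$.
\begin{itemize}
\item[(C1)] If $K$ has characteristic $p$ and $pM=0$, then $H^2(K,M)=0$ \cite[II.2.2]{Serre}.
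\item[(C2)] If $K$ is a local field of characteristic $p$, then each class in $H^2(K,M)$ vanishes over some finite unramified extension. Indeed, the maximal unramified extension has cohomological dimension at most $1$ \cite[II.3.3]{Serre}.
\item[(C3)] If $K$ is a global field of characteristic $p$, $\ell\neq p$ is a prime and $\ell M=0$, put $M^*=\operatorname{Hom}(M,\mu_\ell)$. Then the finite groups $\Sha^2(K,M)$ and $\Sha^1(K,M^*)$ are dual, functorially in $M$ (Poitou--Tate duality, \cite[8.6.7]{NSW}).
\end{itemize}

\begin{lemma}\label{lem:sha}
In the situation of (C3), let $L/K$ be a finite Galois extension such that $\Gamma_L$ acts trivially on $M$ and on $\mu_\ell$. Let $K'/K$ be a separable extension of degree $\ell$ which is linearly disjoint from $L$. Then the restriction $\Sha^2(K,M)\to\Sha^2(K',M)$ is zero.
\end{lemma}
\begin{proof}
Let $\beta'\in\Sha^1(K',M^*)$. Its restriction to $LK'$ is a homomorphism which is trivial at every place, so it vanishes by Chebotarev's theorem. Hence $\beta'$ is inflated from $\Gal(LK'/K')\cong\Gal(L/K)$, and so it is the restriction of a class $\beta\in H^1(K,M^*)$. Its corestriction is $\ell\beta=0$.

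Thus the corestriction $\Sha^1(K',M^*)\to\Sha^1(K,M^*)$ is zero. Under Shapiro's lemma, the restriction map in the statement is induced by the natural map $M\to\Ind_{\Gamma_{K'}}^{\Gamma_K}M$, and this corestriction is induced by its dual. The claim follows from (C3).
\end{proof}

\subsection{Full Torsors}

Let a finite group $N$ carry an action $\theta$ of $\Gamma_K$. We call a torsor $Y\to X$ under $N_\theta$ \emph{full} if $X$ is a dense open subset of an affine space over $K$ and $Y$ is geometrically irreducible. Since $X$ may be shrunk, it is enough that $X$ be a $K$-rational variety. On the generic fibre, a full torsor is the same as a cocycle $\Gamma_{K(\underline{x})}\to N$ whose restriction to $\Gamma_{\overline K(\underline{x})}$ is a surjective homomorphism. Here $\underline{x}$ is a tuple of indeterminates.

Full torsors turn lifts into regular lifts. Recall that purely inseparable extensions do not change absolute Galois groups.

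\begin{prop}\label{prop:proper}
Let $K=k(t)$, let $N$ be normal in a finite group $G$, and let $\rho\colon\Gamma_K\to G/N$ be regular. Let $\psi_0$ be a lift of $\rho$, and let $\theta$ be the action on $N$ given by conjugation through $\psi_0$. If $N_\theta$ has a full torsor over the perfect closure of $K$, then $\rho$ has a regular lift.
\end{prop}
\begin{proof}
The torsor gives a cocycle $\sigma\mapsto a_\sigma$ on $\Gamma_{K(\underline x)}$, and $\psi(\sigma)=a_\sigma\psi_0(\sigma)$ is a homomorphism which agrees with $\rho$ modulo $N$. The image of $\Gamma_{K\kb(\underline x)}$ under $\psi$ contains $N$ because the torsor is full, and it maps onto $G/N$ because $\rho$ is regular. So this image is $G$.

Let $k'/k$ be the extension of degree $|G|$, and let $\chi$ denote the natural map to $\Gal(k'/k)$. By the above, $(\psi,\chi)$ is surjective onto $G\times\Gal(k'/k)$. It factors through the fundamental group of a dense open subset $U$ of affine space over $K$. As $K$ is Hilbertian \cite[Ch.\,13]{FJ}, there is a point of $U(K)$ at which the specialization $(\psi_1,\chi)$ is still surjective. Clearly $\psi_1$ lifts $\rho$.

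The group $G/\psi_1(\Gamma_{K\kb})$ is a quotient of $\Gal(\kb/k)$ of order dividing $|G|$. So the map from $\Gamma_K$ onto it factors through both $\psi_1$ and $\chi$. Since $(\psi_1,\chi)$ is surjective, this group is trivial.
\end{proof}

\noindent
The following notion is a variant of Matzat's GAR property \cite[\S IV.3]{MM}. A non-abelian finite simple group $S$ is \emph{admissible over $k$} if there is a finite group $A$ acting on $S$ such that
\begin{itemize}
\item[(A1)] the induced map $A\to\Out(S)$ is surjective, and
\item[(A2)] $S_\theta$ has a full torsor for every infinite perfect field $K\supseteq k$ and every homomorphism $\theta\colon\Gamma_K\to A$.
\end{itemize}
The action need not be faithful, and $A$ need not contain the inner automorphisms.

\begin{lemma}\label{lem:power}
If $(S,A)$ satisfies (A1) and (A2), then so does $(S^r,A\wr\Sym_r)$ for all $r\geq1$.
\end{lemma}
\begin{proof}
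Condition (A1) holds because $\Out(S^r)=\Out(S)\wr\Sym_r$. Given $\theta\colon\Gamma_K\to A\wr\Sym_r$, choose one index $i$ in each orbit of $\Gamma_K$ on $\{1,\dots,r\}$. Let $\Gamma_{K_i}$ be its stabilizer, and let $\theta_i\colon\Gamma_{K_i}\to A$ be the $i$-th component of $\theta$. Then $(S^r)_\theta=\prod_i\Res_{K_i/K}S_{\theta_i}$. If $Y_i\to X_i$ is a full torsor under $S_{\theta_i}$, then
\[
\prod_i\Res_{K_i/K}Y_i\longrightarrow\prod_i\Res_{K_i/K}X_i
\]
is a torsor under $(S^r)_\theta$. Its base is open in an affine space. Over $\overline K$ its total space is a product of conjugates of the $Y_i$, hence irreducible.
\end{proof}

\subsection{Auxiliary Material}

We use Lagrange interpolation in the following form. Given finitely many pairwise non-conjugate elements $z\in\kb$ and values $a_z\in k(z)$, there is a polynomial in $k[X]$ which takes the value $a_z$ at each $z$. The first lemma adds a condition on the roots.

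\begin{lemma}\label{lem:roots}
Let $\ell\neq p$ be a prime, $b\geq1$, and $m$ prime to $p$. If $c_0\in k[X]$ has no zero in $\mu_m$, then there is a polynomial $c\in k[X]$ which agrees with $c_0$ on $\mu_m$ and whose roots are all nonzero and of multiplicative order divisible by $\ell^b$.
\end{lemma}
\begin{proof}
We may assume $b\geq2$. Let $\xi\in\kb$ have order $\ell^b$ and put $k_1=k(\xi)$. The ring $k[X]/(X^m-1)$ is a product of finite fields, so each of its units is the norm of a unit of $k_1[X]/(X^m-1)$. By Dirichlet's theorem for $k_1[X]$ \cite[Ch.\,4]{Rosen}, every unit class modulo $X(X^m-1)$ contains a monic irreducible polynomial. Hence there is a monic irreducible $c_1\in k_1[X]$ with $c_1(0)=\xi$ whose norm $c\in k[X]$ is congruent to $c_0$ modulo $X^m-1$.

A root of $c_1$ has norm $\pm\xi$ over $k_1$, and this norm is a power of the root. As $b\geq2$, the order of $\pm\xi$ is divisible by $\ell^b$. The same is therefore true of the roots of $c_1$, and of their conjugates, which are the roots of $c$.
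\end{proof}

\noindent
The second lemma is needed because an extension of $k(t)$ may be ramified at all rational places.

\begin{lemma}\label{lem:coordinate}
Let $L$ be a finite Galois extension of $K=k(t)$. There is a change of variable $K'=k(s)$, linearly disjoint from $L\kb$ over $K$, such that the places $s=0$ and $s=\infty$ are unramified in $LK'$.
\end{lemma}
\begin{proof}
The absolute Galois group of $k((t))$ is a semidirect product $I\rtimes C$, where $I$ is the inertia group and $C$ is generated by a lift of Frobenius. Let $J\leq I$ be the subgroup acting trivially on $L$. The fixed field $E$ of $JC$ is a finite, separable, totally ramified extension of $k((t))$, and $LE/E$ is unramified. Write $E=k((u))$ and $t=\varphi(u)$. Then $\varphi\in uk[[u]]$, and $\varphi'\neq0$ by separability.

By Hensel's lemma there is an $n$ such that each power series $\tilde\varphi\equiv\varphi\pmod{u^n}$ equals $\varphi(\lambda(u))$ for some $\lambda\equiv u\pmod{u^2}$. Hence $t=\tilde\varphi(u)$ defines an extension isomorphic to $E/k((t))$. Choose $f\in k[s]$ of prime degree larger than $p$ and $[L:K]$ such that
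\[
f\equiv\varphi(s)\pmod{s^n},\qquad f\equiv\varphi(s-1)\pmod{(s-1)^n}.
\]
Then $t=f(s)$ is a change of variable, and $s=0$ and $s=1$ are unramified in $LK'$. The degree $[K'\kb:K\kb]=\deg f$ is prime to $[L\kb:K\kb]$, which gives linear disjointness. Finally, replace $s$ by $s/(s-1)$.
\end{proof}

\subsection{Overview of the Method}

To realize $G$ we descend along a chief series. At each stage a regular homomorphism $\rho\colon\Gamma_{k(t)}\to G/N$ is given, where $N$ is minimal normal in $G$, and we allow ourselves to replace $k(t)$ by a larger rational function field.

The first task is to find any lift of $\rho$. This comes down to annihilating classes in $H^2$. By (C2), such a class becomes trivial at all places once the points above its ramification locus have degree divisible by a suitable integer, and Section~\ref{sec:poly} provides a substitution which achieves this. What is left of the class lies in $\Sha^2$ and is removed by Lemma~\ref{lem:sha}.

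The second task is to make the lift regular, which by Proposition~\ref{prop:proper} requires a full torsor. Since all embedding problems can be weakly solved, we may choose the lift so that it acts on $N$ through a group $A$ of our choice. For groups of Lie type we take $A$ to normalize a Borel subgroup. The twisted algebraic group is then a rational variety, and its Lang map gives the torsor.

\section{Polynomials with Preimages of Prescribed Degree}\label{sec:poly}

In this section a \emph{stable set} is a finite subset $T\subseteq\kb^\times$ with $\phi_q(T)=T$. A \emph{substitution} is a non-constant polynomial $f\in k[X]$ with $f(0)=0$. Substitutions are closed under composition, and the preimage of a stable set under a substitution is stable. As $k(f(x))\subseteq k(x)$, any divisibility condition on the degrees of the elements of $T$ is inherited by $f^{-1}(T)$.

\subsection{The Prime $p$}

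\begin{lemma}\label{lem:p}
For every stable set $T$ and every $b\geq1$ there is a substitution $f$ with $p^b\mid d(x)$ for all $x\in f^{-1}(T)$.
\end{lemma}
\begin{proof}
Choose a power $Q$ of $q$ with $T\subseteq\F_Q$, and let $f=X^{Q^{p^{b-1}}}-X$. If $f(x)=\tau\in T$, then $\phi_Q^{p^{b-1}}(x)=x+\tau\neq x$ and $\phi_Q^{p^b}(x)=x+p\tau=x$. So $[\F_Q(x):\F_Q]=p^b$, and this degree divides $d(x)$.
\end{proof}

\subsection{The Primes $\ell\neq p$}

Fix a prime $\ell\neq p$. The substitution $X^{\ell^a}$, for large $a$, takes care of those elements of $T$ whose order is divisible by $\ell$. We will reduce to this situation in two steps.

\begin{lemma}\label{lem:coset}
For every stable set $T$ there is a substitution $f$ such that $f^{-1}(T)$ contains no coset of $\mu_\ell$.
\end{lemma}
\begin{proof}
We may assume $T\neq\emptyset$. Call $y\in\kb$ \emph{small} if $y=0$ or $|k(y)|\leq|T|$. Put
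\[
g(X)=X\prod_{y\text{ small}}(X^\ell-y)\in k[X].
\]
We look for $f$ in the form $g(X)+h(X^\ell)$ with $h\in k[X]$. For a generator $\zeta$ of $\mu_\ell$ we have $f(\zeta X)-f(X)=(\zeta-1)g(X)$. So $f$ is non-constant, and if $x\mu_\ell\subseteq f^{-1}(T)$, then $x$ belongs to the finite set
\[
Z=\{x\in\kb \mid (\zeta-1)g(x)\in T-T\},
\]
where $T-T$ is the set of differences. Note that $Z$ contains $0$ and does not depend on $h$.

Choose one element $y$ in each Galois orbit which meets $\{x^\ell\mid x\in Z\}$, together with an $\ell$-th root $x_y$ of $y$. There is an $a_y\in k(y)$ with $g(x_y)+a_y\notin T$. Indeed, if $y$ is small, then $g(x_y)=0$ and we take $a_y=0$; otherwise $k(y)$ has more elements than $T$. Choose $h$ with $h(y)=a_y$ for all these $y$. Then $f(0)=0$ and $f(x_y)\notin T$. A coset contained in the stable set $f^{-1}(T)$ would have one of the cosets $x_y\mu_\ell$ among its conjugates, which is impossible.
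\end{proof}

\noindent
Now let $b\geq1$, and let $T$ be a stable set such that
\begin{equation}\label{eq:hyp}
\mu_\ell\subseteq k(\tau)\text{ for all }\tau\in T,\qquad\text{and}\qquad T\text{ contains no coset of }\mu_\ell.
\end{equation}
Choose a power $Q$ of $q$ with $T\subseteq\F_Q$, and write $Q-1=mr$, where $r$ is a power of $\ell$ and $\ell\nmid m$. Thus $\mu_m$ consists of the elements of $\F_Q^\times$ of order prime to $\ell$.

For each $x\in\mu_m$ there is an element $\omega(x)\in\mu_\ell\cap k(x)$ with $x\,\omega(x)^m\notin T$. If $x\notin T$ we take $\omega(x)=1$. If $x\in T$ we use \eqref{eq:hyp} and the fact that the $m$-th power map permutes $\mu_\ell$. Making the choice on representatives of the Galois orbits, we can arrange $\omega(x^q)=\omega(x)^q$. The map $x\mapsto x^r$ permutes $\mu_m$ and commutes with $\phi_q$. Hence interpolation and Lemma~\ref{lem:roots} give a polynomial $c=\sum_ic_iX^i\in k[X]$ with
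\[
c(x^r)=\omega(x)\qquad(x\in\mu_m),
\]
all of whose roots are nonzero and have order divisible by $\ell^b$. We define
\[
\Lambda(Y)=\sum_ic_iY^{Q^i},\qquad R(X)=X\cdot\Big(\sum_ic_iX^{(Q^i-1)/m}\Big)^m .
\]
The additive polynomial $\Lambda$ acts on $\kb$ as the $\F_Q$-linear map $c(\phi_Q)$. The polynomial $R$ is a substitution, and
\begin{equation}\label{eq:semi}
R(Y^m)=\Lambda(Y)^m .
\end{equation}
Since $(Q^i-1)/m=r(1+Q+\dots+Q^{i-1})$, we have $R(x)=x\,c(x^r)^m$ for $x\in\F_Q^\times$. In particular,
\begin{equation}\label{eq:avoid}
R(x)=x\,\omega(x)^m\notin T\qquad(x\in\mu_m).
\end{equation}

\begin{prop}\label{prop:ell}
Let $T$ satisfy \eqref{eq:hyp}, and let $R$ be as above. Then
\begin{enumerate}
\item For every $x\in R^{-1}(T)$, either the order of $x$ is divisible by $\ell$, or $\ell^b\mid d(x)$.
\item For large $a$, the substitution $f=R(X^{\ell^a})$ satisfies $\ell^b\mid d(u)$ for all $u\in f^{-1}(T)$.
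\end{enumerate}
\end{prop}
\begin{proof}
a) Let $R(x)=\tau\in T$. Choose $y\in\kb^\times$ with $y^m=x$ and put $z=\Lambda(y)$. By \eqref{eq:semi} we have $z^m=\tau$. Hence $\phi_Q(z)=\lambda z$, where $\lambda=z^{Q-1}=\tau^r$ lies in $\mu_m\subseteq\F_Q$. It follows that $\Lambda(z)=c(\lambda)z$, with $c(\lambda)\in\F_Q^\times$. Therefore
\[
w=y-c(\lambda)^{-1}z\quad\text{satisfies}\quad c(\phi_Q)\,w=0 .
\]
If $w=0$, then $x=c(\lambda)^{-m}\tau\in\F_Q^\times$. By \eqref{eq:avoid}, $x\notin\mu_m$, so the order of $x$ is divisible by $\ell$.

Suppose that $w\neq0$, and let $e=[\F_Q(x):\F_Q]$. Then $\phi_Q^e(y)\in\mu_my$. Since $\phi_Q$ fixes $\mu_m$ elementwise, $\phi_Q^{em}$ fixes $y$. It also fixes $z$, and hence $w$. So the nonzero vector $w$ is annihilated by both $c(\phi_Q)$ and $\phi_Q^{em}-1$, and the polynomials $c$ and $X^{em}-1$ have a common root. The order of this root divides $em$ and is divisible by $\ell^b$. As $\ell\nmid m$, we obtain $\ell^b\mid e$, and $e$ divides $d(x)$.

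\medskip\noindent
b) Choose $a$ so large that the order of $q$ modulo $\ell^{a+1}$ is divisible by $\ell^b$. Let $f(u)\in T$ and $x=u^{\ell^a}$. If $\ell^b\mid d(x)$, then $\ell^b\mid d(u)$. Otherwise the order of $x$ is divisible by $\ell$, so that the order of $u$ is divisible by $\ell^{a+1}$. Then $\ell^{a+1}\mid q^{d(u)}-1$, and again $\ell^b\mid d(u)$.
\end{proof}

\noindent
As an example, take $q=Q=7$, $\ell^b=2$ and $T=\{1,3\}$, so that $m=3$ and $r=2$. The polynomial $c=X+2$ has a root of order $6$ and gives $R=X(X^2+2)^3$. This maps the squares $1,2,4$ to $6,5,4$, so \eqref{eq:avoid} holds. The only roots of $R-1$ and $R-3$ in $\F_7$ are the non-squares $6$ and $3$, and their other roots have degrees $6$ and $2$, respectively. Thus for $f=X^2(X^4+2)^3$, all irreducible factors of $(f-1)(f-3)$ have even degree.

\subsection{Arbitrary Degrees}

\begin{thm}\label{thm:degrees}
For every stable set $T$ and every $n\geq1$ there is a substitution $f$ with $f'\neq0$ such that $n\mid d(x)$ for all $x\in f^{-1}(T)$.
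\end{thm}
\begin{proof}
We first ignore the condition $f'\neq0$ and use induction on $n$, for all $T$ at once. The case $n=1$ is trivial. If $n=n_1n_2$ with coprime $n_1,n_2>1$, choose $f_1$ for $(T,n_1)$ and $f_2$ for $(f_1^{-1}(T),n_2)$, and take $f_1\circ f_2$. Powers of $p$ are covered by Lemma~\ref{lem:p}.

There remains $n=\ell^b$ with $\ell\neq p$. By induction there is an $f_1$ such that all elements of $T_1=f_1^{-1}(T)$ have degree divisible by $\ell-1$. Since $\ell\mid q^{\ell-1}-1$, each of them generates a field containing $\mu_\ell$. Lemma~\ref{lem:coset} gives an $f_2$ such that $T_2=f_2^{-1}(T_1)$ contains no coset of $\mu_\ell$. Then $T_2$ satisfies both parts of \eqref{eq:hyp}. If $f_3$ is given by Proposition~\ref{prop:ell} for $T_2$, then $f=f_1\circ f_2\circ f_3$ has the required property.

Finally, write $f=g(X^{p^j})$ with $g'\neq0$. The elements of $g^{-1}(T)$ are the $p^j$-th powers of those of $f^{-1}(T)$ and have the same degrees. So we may replace $f$ by $g$.
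\end{proof}

\noindent
Equivalently, for every $P\in k[X]$ with $P(0)\neq0$ there is a substitution $f$ such that all irreducible factors of $P(f(X))$ have degree divisible by $n$.

\section{Weak Solutions after a Change of Variable}\label{sec:weak}

\begin{thm}\label{thm:weak}
Let $K=k(t)$, and let $L/K$ be a finite Galois extension. Then
\begin{enumerate}
\item If $M$ is a finite $\Gamma_K$-module annihilated by a prime $\ell$, then every $\alpha\in H^2(K,M)$ vanishes after a change of variable which is linearly disjoint from $L\kb$.
\item Every embedding problem $(\pi\colon G\to H,\ \rho\colon\Gamma_K\to H)$ has a lift after a change of variable which is linearly disjoint from $L\kb$.
\end{enumerate}
\end{thm}
\begin{proof}
We may perform several changes of variable in succession. For if $K_1$ is linearly disjoint from $L\kb$ over $K$, and $K_2$ is linearly disjoint from $LK_1\kb$ over $K_1$, then $K_2$ is linearly disjoint from $L\kb$ over $K$.

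\medskip\noindent
a) By (C1) we may assume $\ell\neq p$. Enlarge $L$ so that $\Gamma_L$ acts trivially on $M$ and $\mu_\ell$, and so that $\alpha$ is inflated from $\Gal(L/K)$. By Lemma~\ref{lem:coordinate} we may assume that $t=0$ and $t=\infty$ are unramified in $L$. The ramified places then correspond to the Galois orbits in a stable set $T\subseteq\kb^\times$.

At an unramified place $v$, the localization $\alpha_v$ is inflated from $H^2(\widehat{\mathbb Z},M)=0$. At a ramified place $v$, it vanishes over the unramified extension of some degree $n_v$, by (C2). Let $n$ be the product of the numbers $n_v\deg v$ over the ramified places. Take $f$ as in Theorem~\ref{thm:degrees} for $T$ and $n$, and define
\[
K_1=k(s_1),\quad t=f(s_1),\qquad K_2=k(s_2),\quad s_1=s_2^{\,\ell}.
\]
Every place $w$ of $K_1$ above a ramified place $v$ has degree divisible by $n$. Its residue degree over $v$ is therefore divisible by $n_v$, and $\alpha$ vanishes at $w$. Hence the restriction of $\alpha$ to $K_1$ lies in $\Sha^2(K_1,M)$.

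The place $t=\infty$ is totally ramified in $K_2$ and unramified in the Galois extension $L\kb$. So $K_2$ is linearly disjoint from $L\kb$ over $K$, and consequently from $LK_1$ over $K_1$. Lemma~\ref{lem:sha} now shows that $\alpha$ vanishes over $K_2$.

\medskip\noindent
b) We use induction on $|G|$, and we may assume $\ker\pi\neq1$. If a proper subgroup of $G$ maps onto $H$, we replace $G$ by this subgroup. Otherwise $\ker\pi$ lies in the Frattini subgroup of $G$ and is nilpotent. It then contains a minimal normal subgroup $M$ of $G$, which is elementary abelian. By induction, $\rho$ lifts to $G/M$ after a change of variable. The obstruction to lifting further to $G$ is a class in $H^2$ with coefficients in $M$, and a) removes it.
\end{proof}

\noindent
For $M=\mu_2$ this settles Yanchevski\u{\i}'s question \cite[Question~1.3]{Bou}.

\begin{cor}\label{cor:conic}
Let $X$ be an integral variety over a finite field $k$, and let $X\to\PP^1_k$ be a morphism whose generic fibre is a Severi--Brauer variety, for instance a smooth conic. Then $X$ is unirational over $k$.
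\end{cor}
\begin{proof}
A class in $\Br(k(t))$ of prime order $\ell\neq p$ comes from $H^2(k(t),\mu_\ell)$, so it vanishes after a change of variable. A class of order $p$ vanishes over $k(t^{1/p})$. By induction on the order, every class in $\Br(k(t))$ vanishes over a finite extension of the form $k(s)$. Over such a field the generic fibre of $X$ becomes a projective space. Hence $k(X)$ is contained in a purely transcendental extension of $k$.
\end{proof}

\section{Torsors for the Chief Factors}\label{sec:torsors}

Throughout this section, $K$ is an infinite perfect field containing $k$.

\subsection{The Elementary Abelian Groups}

The next statement is the usual construction behind split embedding problems with abelian kernel (cf.~\cite[\S IV.2]{MM}).

\begin{prop}\label{prop:abelian}
If $M$ is a finite elementary abelian $\ell$-group with an action $\theta$ of $\Gamma_K$, then $M_\theta$ has a full torsor.
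\end{prop}
\begin{proof}
Let $L/K$ be a finite Galois extension such that $\Gamma_L$ acts trivially on $M$, and such that $\mu_\ell\subseteq L$ if $\ell\neq p$. Consider the $\ell$-th power map on $\Res_{L/K}\mathbb G_m$ if $\ell\neq p$, and the Artin--Schreier map on $\Res_{L/K}\mathbb G_a$ if $\ell=p$. In both cases this is a full torsor under the module $\F_\ell[\Gal(L/K)]$. Now $M$ is a quotient of a direct sum of copies of this module, and products and quotients of full torsors are full.
\end{proof}

\subsection{The Groups of Lie Type}

Let $S$ be a simple group of Lie type in characteristic $p$. We recall its standard description from \cite[\S\S2.2,\,2.5]{GLS}. Let $\G_0$ be the simply connected simple group of the appropriate type, with its split $\F_p$-structure, a pinning, and the corresponding Borel subgroup and maximal torus $\B_0\geq\T_0$. Put $\tau=\phi_p$, except in types $\mathrm B_2$ and $\mathrm F_4$ for $p=2$ and type $\mathrm G_2$ for $p=3$. In these cases let $\tau$ be the exceptional isogeny, which preserves $\B_0$ and $\T_0$ and satisfies $\tau^2=\phi_p$. Let $D$ be the group of graph automorphisms preserving the pinning. It commutes with $\tau$, and it is trivial in the exceptional cases. Then
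\[
S=\G_0^{F_0}/Z(\G_0^{F_0}),\qquad F_0=\gamma\tau^a,
\]
for some $\gamma\in D$ and $a\geq1$. By Steinberg's theorem \cite[Thm.\,2.5.1]{GLS}, the group $\Out(S)$ is generated by the images of the following automorphisms: the conjugations by elements of $(\T_0/Z(\G_0))^{F_0}$, the elements of $D$ which commute with $\gamma$, and $\tau$.

The map $\tau$ is not an automorphism of the algebraic group $\G_0$. We therefore pass to $\G=\G_0^{\,a}$, with $\B=\B_0^{\,a}$ and $\T=\T_0^{\,a}$. Let $\tau$ and $D$ act diagonally, and put
\[
\nu(g_1,\dots,g_a)=(\gamma g_a,g_1,\dots,g_{a-1}),\qquad F=\nu\tau=\tau\nu .
\]
An element is fixed by $F$ if and only if $g_{i+1}=\tau g_i$ for $i<a$ and $F_0g_1=g_1$. So the first projection identifies $\G^F$ with $\G_0^{F_0}$.

Let $A$ be the group of all automorphisms of the algebraic group $\G$ which commute with $F$ and preserve $\B$ and $\T$. The inner automorphisms in $A$ have finite index and form the finite group $(\T/Z(\G))^F$. Thus $A$ is finite, and it acts on $S=\G^F/Z(\G^F)$.

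\begin{thm}\label{thm:lie}
Every simple group $S$ of Lie type in characteristic $p$ is admissible over $k$. More precisely, with $A$ as above,
\begin{enumerate}
\item The map $A\to\Out(S)$ is surjective.
\item For every $\theta\colon\Gamma_K\to A$, the group $S_\theta$ has a full torsor.
\end{enumerate}
\end{thm}
\begin{proof}
a) The first projection identifies $(\T/Z(\G))^F$ with $(\T_0/Z(\G_0))^{F_0}$. An element of $D$ which commutes with $\gamma$ also commutes with $\nu$, so it lies in $A$. Finally, $\nu^{-1}$ lies in $A$ and acts on $\G^F$ as $\tau$. So $A$ induces all of Steinberg's generators.

\medskip\noindent
b) Put $F'=F$ if $\tau=\phi_p$, and $F'=F^2$ otherwise. Then $F'$ is the product of $\phi_p$ with an automorphism of finite order which commutes with $\phi_p$. It is therefore the Frobenius endomorphism of an $\F_p$-structure on $\G$, and we use this structure from now on. The map $F$ and the elements of $A$ commute with $F'$, and $\B$ and $\T$ are $F'$-stable. So all of them are defined over $\F_p$. Moreover, $\G^F\subseteq\G^{F'}=\G(\F_p)$.

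The differential of $F$ is nilpotent. Hence the Lang map
\[
\G\longrightarrow\G,\qquad g\longmapsto g\,F(g)^{-1},
\]
is \'etale, and by the Lang--Steinberg theorem it is a torsor under the constant group $\G^F$. It is $A$-equivariant. Extending scalars to $K$ and twisting by $\theta$, we obtain a torsor $\G_\theta\to\G_\theta$ under $(\G^F)_\theta$. Dividing by $Z(\G^F)$ gives an $S_\theta$-torsor over $\G_\theta$ whose total space is geometrically irreducible.

It remains to see that $\G_\theta$ is $K$-rational. As $A$ preserves $\B$ and $\T$, the group $\G_\theta$ has a Borel subgroup $\B_\theta$ and a maximal torus $\T_\theta\leq\B_\theta$ over $K$. Its big cell is $\mathcal U^-\times\T_\theta\times\mathcal U$, where $\mathcal U$ and $\mathcal U^-$ are the unipotent radicals of $\B_\theta$ and of the opposite Borel subgroup. These are affine spaces, since $K$ is perfect. Since $\G$ is simply connected, the fundamental weights form a basis of the character group of $\T_\theta$, and $\Gamma_K$ permutes this basis. So $\T_\theta$ is a product of tori $\Res_{L/K}\mathbb G_m$, and it is open in an affine space.
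\end{proof}

\noindent
For trivial $\theta$, this is the torsor underlying the Frobenius modules of \cite{Matzat,AM} and the coverings of \cite{Nori}.

\subsection{The Alternating Groups}

Let $n\geq5$ and $n\neq6$. The group $A=\langle(1\,2)\rangle$ maps onto $\Out(\Alt_n)$. Fix $\theta\colon\Gamma_K\to A$.

Suppose that $E$ is a rational function field over $K$ and that $\psi\colon\Gamma_E\to\Sym_n$ is surjective on $\Gamma_{E\overline K}$. Let $E_\theta/E$ be the quadratic extension defined by the character $\sgn(\psi)\sgn(\theta)$. On $\Gamma_{E_\theta}$, the map $\sigma\mapsto\psi(\sigma)\theta(\sigma)^{-1}$ is a cocycle with values in $(\Alt_n)_\theta$, and it maps $\Gamma_{E_\theta\overline K}$ onto $\Alt_n$. So we obtain a full torsor provided that $E_\theta$ is rational over $K$. We find such $\psi$ by variations on the classical trinomial construction, using Jordan's theorem that a primitive group containing a transposition is the symmetric group.

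\begin{thm}\label{thm:alt}
For $n\geq5$, $n\neq6$, the group $\Alt_n$ is admissible over every finite field.
\end{thm}
\begin{proof}
Let first $p$ be odd. Take $E=K(a,b)$, and let $\psi$ be the action on the roots $x_1,\dots,x_n$ of the separable irreducible polynomial
\[
f=h(X)+aX+b,\qquad h=\begin{cases}X^n&\text{if }p\nmid n(n-1),\\ X^n+X^2&\text{if }p\mid n(n-1).\end{cases}
\]
Over $\overline K(a,b,x_1)=\overline K(a,x_1)$, the cofactor $\frac{h(X)-h(x_1)}{X-x_1}+a$ is irreducible, because it is monic of degree one in $a$. So the geometric Galois group is doubly transitive. The polynomials $X^n-nX+n-1$ in the first case and $X^2(X^{n-2}+1)$ in the second are specializations of $f$ with one double root and no other multiple roots. If we specialize only $a$, the Galois group over $\overline K(b)$ thus has an inertia group generated by a transposition. Hence the geometric Galois group of $f$ is $\Sym_n$.

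We have $E_\theta=E(\sqrt{\delta\Delta})$, where $\Delta=\prod_if'(x_i)$ and $\delta\in K^\times$. This field is rational if, up to squares and constants, $\Delta$ is one of two generators of $E$ over $K$. There are three cases.
\begin{itemize}
\item[-] If $p\nmid n(n-1)$, then $\Delta=n^nb^{n-1}+(1-n)^{n-1}a^n$. Put $u=b/a$ and $v=a^n/b^{n-1}$. Then $a=vu^{n-1}$, $b=vu^n$, and
\[
\Delta=u^{n(n-1)}v^{n-1}\big(n^n+(1-n)^{n-1}v\big).
\]
Up to squares, this has degree one in $v$ for odd $n$, and in $1/v$ for even $n$.
\item[-] If $p\mid n$, then $f'=2X+a$. So $\Delta=(-2)^nf(-a/2)$, which has degree one in $b$.
\item[-] If $p\mid n-1$, then $x_if'(x_i)=x_i^2-b$. So $\Delta=\pm f(\sqrt b)f(-\sqrt b)/b$. Up to sign, this equals
\[
(a+b^{(n-1)/2})^2-4b\quad(n\text{ odd}),\qquad a^2-b\,(2+b^{(n-2)/2})^2\quad(n\text{ even}).
\]
Put $a_1=(a+b^{(n-1)/2})/2$ or $a_1=a/(2+b^{(n-2)/2})$, respectively. Then $E=K(a_1,b)$, and $\Delta$ equals $a_1^2-b$ up to sign and squares.
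\end{itemize}

\medskip\noindent
Let now $p=2$. Take $E=K(t)$, and let $\psi$ be the monodromy of $g(X)=t$, where $g$ is the following rational function of degree $n$.

For odd $n$ let $g=X^{n-2}(X+1)^2$, so that $g'=X^{n-3}(X+1)^2$. The map $g$ is tamely ramified at $\infty$ and $0$, with indices $n$ and $n-2$. Its only other ramification point is $X=1$, with index $2$ and different exponent $2$. The inertia group over $t=0$ contains an $(n-2)$-cycle and a transposition. A block of imprimitivity with more than one element has odd size, hence at least three elements. If it contains a fixed point of the $(n-2)$-cycle, it is stable under this cycle and contains its whole support, so it has size $n$. Hence the geometric group is primitive and equals $\Sym_n$.

For even $n=2j$ choose $\alpha\in K\setminus\F_2$ and let
\[
g=\frac{X^{n-1}(X+1)}{X+\alpha^2},\qquad\text{so that}\qquad g'=\frac{X^{n-2}(X+\alpha)^2}{(X+\alpha^2)^2}.
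\]
This map is tamely ramified at $0$ and $\infty$, with index $n-1$. Its only other ramification point is $X=\alpha$, with different exponent $2$ and $g(\alpha)=\alpha^{n-2}$. The numerator of $g-\alpha^{n-2}$ is
\[
(X^j+\alpha^j)^2+X(X^{j-1}+\alpha^{j-1})^2 .
\]
Exactly one of $j$ and $j-1$ is odd, so this vanishes to order exactly $2$ at $\alpha$. The geometric group is thus transitive and contains an $(n-1)$-cycle and a transposition. Again it equals $\Sym_n$.

In both cases the tame inertia has odd order. So $E_\theta\overline K/\overline K(t)$ is ramified only over the image $t_0\in K$ of the wild point, and the different exponent there is $2$. By the Riemann--Hurwitz formula, $E_\theta$ has genus zero. The unique point above $t_0$ is $K$-rational, so $E_\theta$ is rational over $K$.
\end{proof}

\subsection{Further Simple Groups}

Other groups can be added whenever they have a one-variable GA-realization in the sense of \cite[\S IV.3]{MM}.

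\begin{prop}\label{prop:GA}
Let $S$ be a non-abelian finite simple group. Suppose that there is a regular Galois extension $E/k(t)$ with group $\Aut(S)$ such that the fixed field $E^S$ has genus zero. Then $S$ is admissible over $k$. In particular, this holds if $\Out(S)=1$ and $S$ is regular over $k$.
\end{prop}
\begin{proof}
Since $k$ is finite, $E^S$ is rational. So $E/E^S$ corresponds to an $\Aut(S)$-equivariant covering $Y\to\PP^1_k$, where $\Aut(S)$ acts on $\PP^1_k$ through $\PGL_2(k)$. Let $A$ be the fibre product of $\Aut(S)$ and $\GL_2(k)$ over $\PGL_2(k)$. It satisfies (A1). Twisting the covering by $\theta\colon\Gamma_K\to A$ gives, away from the branch points, a geometrically irreducible $S_\theta$-torsor. Its base is open in a twist of $\PP^1$ by a cocycle with values in $\GL_2$. By Hilbert's Theorem~90 this twist is $\PP^1_K$.
\end{proof}

\section{Galois Realizations for Composite Groups}\label{sec:main}

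\begin{thm}\label{thm:main}
Let $k$ be a finite field of characteristic $p$, and let $N$ be a normal subgroup of a finite group $G$. Suppose that each composition factor of $N$ is cyclic, alternating of degree $\neq6$, of Lie type in characteristic $p$, or otherwise admissible over $k$. Then
\begin{enumerate}
\item For every regular $\rho\colon\Gamma_{k(t)}\to G/N$ there are a change of variable $k(s)/k(t)$ and a regular homomorphism $\Gamma_{k(s)}\to G$ which lifts the restriction of $\rho$.
\item The group $G$ is regular over $k$ if and only if $G/N$ is regular over $k$.
\end{enumerate}
\end{thm}
\begin{proof}
a) By Theorems~\ref{thm:lie} and~\ref{thm:alt}, all non-abelian composition factors of $N$ are admissible. By induction along a chief series of $G$ through $N$, we may assume that $N$ is minimal normal in $G$. Let $L$ be the fixed field of $\ker\rho$. All changes of variable below are chosen linearly disjoint from $L\kb$, so that $\rho$ stays regular.

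Suppose that $N$ is abelian. By Theorem~\ref{thm:weak}\,b), $\rho$ has a lift after a change of variable. Propositions~\ref{prop:abelian} and~\ref{prop:proper} then give a regular lift.

Otherwise $N\cong S^r$, where $S$ is admissible, with associated group $A$. Put
\[
\widetilde G=\{(g,a)\in G\times(A\wr\Sym_r)\mid g\text{ and }a\text{ induce the same automorphism of }N\}.
\]
By Lemma~\ref{lem:power}, every automorphism of $N$ differs by an inner automorphism from one induced by $A\wr\Sym_r$. So the first projection maps $\widetilde G$ onto $G/N$. By Theorem~\ref{thm:weak}\,b), there are a change of variable $k(s)$ and a lift
\[
(\psi_0,\theta)\colon\Gamma_{k(s)}\longrightarrow\widetilde G
\]
of $\rho$. Then $\psi_0$ is a lift of $\rho$ to $G$ which acts on $N$ through $\theta$. By Lemma~\ref{lem:power}, $N_\theta$ has a full torsor over the perfect closure of $k(s)$. Proposition~\ref{prop:proper} gives a regular lift.

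\medskip\noindent
b) One implication follows from a). The other holds because quotients of regular groups are regular.
\end{proof}

\begin{cor}\label{cor:all}
Let $G$ be a finite group each of whose composition factors is cyclic, alternating of degree $\neq6$, or of Lie type in characteristic $p$. Then $G$ is regular over $\F_p$. Consequently, $G$ is a Galois group over every Hilbertian field of characteristic $p$, and in particular over every global field of characteristic $p$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} with $k=\F_p$ and $N=G$. A regular extension of $\F_p(t)$ keeps its Galois group over $K(t)$ for every field $K\supseteq\F_p$, and it can be specialized if $K$ is Hilbertian.
\end{proof}

\noindent
For example, let $S$ be simple of Lie type over an arbitrary finite field of characteristic $p$. The corollary applies to $\Aut(S)$, to all central extensions of $S$, and to all extensions of $S$ by finite modules of any characteristic, whether split or not. It also applies to iterated extensions of such groups. The next consequence involves no hypothesis on the non-abelian composition factors.

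\begin{cor}
A finite group is regular over a finite field $k$ if and only if its quotient by the solvable radical is. In particular, every finite Frattini cover of a group which is regular over $k$ is again regular over $k$.
\end{cor}
\begin{proof}
Take for $N$ the solvable radical, or the kernel of the Frattini cover, which is nilpotent.
\end{proof}

\begin{cor}
For every $n$ there is a bound $p_0(n)$ such that, for all primes $p\geq p_0(n)$, every finite subgroup of $\GL_n(\overline{\F}_p)$ is regular over $\F_p$.
\end{cor}
\begin{proof}
By Larsen and Pink \cite[Thm.\,0.2]{LP}, there is a constant $J(n)$ with the following property. For $p\geq5$, every finite subgroup $G\leq\GL_n(\overline{\F}_p)$ has a normal subgroup $N$ of index at most $J(n)$ whose composition factors are cyclic or of Lie type in characteristic $p$. By Fried and V\"olklein~\cite{FV}, each finite group is regular over $\F_p$ for all but finitely many $p$. Choose $p_0(n)\geq5$ such that all groups of order at most $J(n)$ are regular over $\F_p$ for $p\geq p_0(n)$, and apply Theorem~\ref{thm:main}.
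\end{proof}

\end{document}
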